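# Optimal interior regularity for a nonlocal doubly nonlinear evolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hynd and Lindgren proved that bounded viscosity solutions of $|v_t|^{p-2}v_t+(-\Delta_p)^sv=0$, $p\ge2$, are Hölder continuous with some small exponent. Under the same hypotheses we find the optimal exponents. For every $s\in(0,1)$, solutions are Lipschitz in time. They are Lipschitz in space if $sp\ge p-2$. Otherwise they are $C^{sp/(p-2)}$ in space, and this exponent cannot be improved. We also treat $1<p<2$, and we show that bounded fractional $p$-harmonic functions are locally Lipschitz for all $s$ and $p$.

## 1. Introduction

Let $0<s<1<p<\infty$. We study

$$|v_t|^{p-2}v_t+(-\Delta_p)^sv=0,\tag{1.1}$$

where

$$(-\Delta_p)^sv(x)=2\,\mathrm{P.V.}\int_{\mathbb R^n}\frac{|v(x)-v(y)|^{p-2}(v(x)-v(y))}{|x-y|^{n+sp}}\,\mathrm dy .$$

Write $Q_R=B_R\times(-R,0]$ and $\|v\|=\sup_{\mathbb R^n\times(-2,0]}|v|$, and put

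$$\alpha_*=\begin{cases}1,& sp\ge p-2,\\ sp/(p-2),& sp<p-2.\end{cases}$$

### Previous results

For $p\ge2$, Hynd and Lindgren [HL1, Theorem 1.1] proved that viscosity solutions of (1.1) in $Q_2$ satisfy $\|v\|_{C^\alpha(Q_1)}\le C\|v\|$ for an unspecified $\alpha>0$. To my knowledge this is still the best result for (1.1). More is known for three related equations.

* For the local equation $|v_t|^{p-2}v_t=\Delta_pv$ with $p\ge2$, solutions are Lipschitz in space and $C^{(p-1)/p}$ in time [HL2].
* For $v_t+(-\Delta_p)^sv=0$ with $p>2$ and $sp>p-2$, Jesus, Sobral and Urbano [JSU] improved the exponents of [BLS]. They proved Lipschitz continuity in space, and also in time if $sp<p-1$. They assume that the tail is continuous in time, and they suggest that their strategy could apply to (1.1). In the same setting, Giovagnoli, Jesus and Silvestre [GJS] proved $C^{1,\alpha}$ regularity in space for some $\alpha>0$, and deduced $C^1$ regularity in time when $sp<p-1+\alpha$. Prasad [P] proved spatial Lipschitz continuity for $p>1$ and $sp>p-1$ with bounded tails.
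* Fractional $p$-harmonic functions are Hölder continuous with exponents up to $\alpha_*$, and Lipschitz when $sp>p-2$ [BDLMS, BT, BS].

### New results

**Theorem 1.** Let $p\ge2$ and $s\in(0,1)$, and let $v$ be a bounded viscosity solution of (1.1) in $Q_2$. Then, with $C=C(n,s,p)$,

$$|v(x,t)-v(y,\tau)|\le C\|v\|\big(|x-y|^{\alpha_*}+|t-\tau|\big)\qquad\text{for }(x,t),(y,\tau)\in Q_1 .$$

The hypotheses are those of [HL1]. In particular, $v$ is only bounded and measurable outside $B_2$. The exponent $1$ is the top of the Hölder scale, and already for $p=2$ the derivative $v_t$ can jump [BLS, Remark 1.3]. The exponent $\alpha_*$ is also optimal when it is less than $1$.

**Theorem 2.** Let $sp<p-2$ and $\alpha_*<\alpha<1$. There are a bounded viscosity solution $v$ of (1.1) in $Q_2$ and a constant $c>0$ such that $v(x,t)-v(0,t)\ge c|x|^\alpha$ in $Q_2$.

The next theorem concerns a range not treated in [HL1].

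**Theorem 3.** Let $1<p<2$ and $s\in(0,1)$. Bounded viscosity solutions of (1.1) in $Q_2$ satisfy $|v(x,t)-v(y,\tau)|\le C\|v\|\big(|x-y|+\varpi(|t-\tau|)\big)$ in $Q_1$, where

$$\varpi(h)=\begin{cases}h,& sp<p-1,\\ h\,(\log(e/h))^{1/(p-1)},& sp=p-1,\\ h^{(p-1)/(sp)},& sp>p-1.\end{cases}$$

I do not claim that the last two moduli are optimal.

**Theorem 4.**

(a) Theorems 1 and 2 hold for $|v_t|^{q-2}v_t+(-\Delta_p)^sv=0$ with any $p,q\ge2$. The factor $C\|v\|$ is replaced by a constant depending on $n,s,p,q$ and an upper bound for $\|v\|$.

(b) For all $p>1$ and $s\in(0,1)$, a bounded viscosity solution of $(-\Delta_p)^sv=0$ in $B_2$ satisfies $|v(x)-v(y)|\le C\sup_{\mathbb R^n}|v|\,|x-y|$ in $B_1$.

For $q=2$, part (a) removes the restrictions on $s$ in the time-Lipschitz results of [JSU, GJS]. Part (b) is new for $sp\le p-2$, and by [KKL] it applies to bounded continuous weak solutions. As in [HL1], our solutions are globally bounded, whereas the other nonlocal papers above allow a finite tail.

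### Method

The spatial estimate uses the Ishii–Lions method [IL], adapted to nonlocal equations in [BCI] and to the fractional $p$-Laplacian in [BT]. When $sp\le p-2$ we replace the usual concavity gain by a gain from long jumps, starting at a scale selected by the solution. This is related to the basic coupling of jump processes; see [LW]. Working at Lebesgue times avoids any continuity assumption on the tail.

Barriers give Lipschitz continuity in time only when $sp<p-1$. For $p\ge 2$ and $sp\ge p-1$ we bound $(-\Delta_p)^sv$ itself by a De Giorgi iteration that needs no lower bound on the linearized kernel. De Giorgi iterations for this linearized operator are applied to $\nabla v$ in [GJS]. For $v_t=\Delta_pv$, a bound on $v_t$ was obtained in [LLYZ] by Bernstein's method.

## 2. Preliminaries

Set

$$\sigma=sp,\quad \mu=p-\sigma>0,\quad \nu=\min\{1,p-1\},\quad J(a)=|a|^{p-2}a,\quad K(z)=c_0|z|^{-n-\sigma}.$$

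For an even kernel $0\le k\le K$ let

$$L_ku(x)=\mathrm{P.V.}\int J(u(x+z)-u(x))\,k(z)\,\mathrm dz,\qquad L=L_K .$$

If $V\ge\|v\|$, then $u=v/(2V)$ solves

$$u_t=\beta(Lu)\ \text{ in }Q_2,\qquad |u|\le\tfrac12,\qquad \beta(a)=|a|^{\gamma-1}a,\tag{2.1}$$

with $\gamma=1/(q-1)$ and $c_0=2(2V)^{p-q}$. For (1.1) we have $q=p$ and $c_0=2$. We therefore assume throughout that **either $p\ge2$ and $0<\gamma\le1$, or $p<2$ and $\gamma=1/(p-1)$.** Unless stated otherwise, constants depend only on $n,s,p,\gamma,c_0$.

We will often use

$$J(b)-J(a)\simeq(|a|+|b|)^{p-2}(b-a)\qquad(a<b).\tag{2.2}$$

For $\rho>0$ we split $K=K_\rho+K^\rho$, where $K^\rho(z)=c_0\max\{|z|,\rho\}^{-n-\sigma}$. Then $K_\rho\ge0$ vanishes outside $B_\rho$, and $\|\nabla K^\rho\|_{L^1}=C\rho^{-1-\sigma}$.

Let $\phi\in C^2(B_\delta)$ with $\phi(0)=0$, $\nabla\phi(0)=\xi$ and $|D^2\phi|\le\Theta$. Subtracting the odd function $J(\xi\cdot z)$ and using (2.2) gives

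$$\Big|\mathrm{P.V.}\int_{B_\delta}J(\phi)\,k\Big|\le C\Theta\delta^\mu\cdot\begin{cases}(|\xi|+\Theta\delta)^{p-2},&p\ge2,\\ |\xi|^{p-2},&p<2,\ \xi\ne0.\end{cases}\tag{2.3}$$

For $p<2$ we used that $|z_1|^{p-2}$ is integrable on the unit sphere.

**Definition.** Let $u$ be bounded and Borel on $\mathbb R^n\times(-2,0]$, and continuous in $Q_2$. It is a *subsolution* if, whenever $\phi\in C^{2,1}_{x,t}$ touches $u$ from above at $(x_0,t_0)\in B_2\times(-2,0)$, we have $\phi_t\le\beta(L\phi^{(\rho)})$ at $(x_0,t_0)$ for all small $\rho$. Here $\phi^{(\rho)}$ equals $\phi$ for $x\in B_\rho(x_0)$ and $u$ elsewhere. It is a *solution* if $u$ and $-u$ are subsolutions.

For $p\ge2$ this is the definition of [HL1]. For $p<2$, in the spirit of [KKL], we require the inequality only if $\nabla\phi(x_0,t_0)\ne0$ or $\phi=\chi(t)+b|x-x_0|^{p'}$, where $p'=p/(p-1)$.

When $u$ is touched from above by such a function, $L\phi^{(\rho)}$ decreases as $\rho\downarrow0$, and the contribution of $B_\rho$ tends to zero. Hence the principal value $Lu\in[-\infty,\infty)$ exists at the touching point. As observed in [HL1], the subsolution inequality then reads

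$$\phi_t(x_0,t_0)\le\beta(Lu(x_0,t_0)).\tag{2.4}$$

Write $D^-S(t)=\limsup_{h\downarrow0}\,(S(t)-S(t-h))/h$.

**Lemma 2.1.** Let $u$ solve (2.1). There is a null set $\mathcal N\subset(-2,0)$ with the following property. Suppose that $t_0\in(-2,0)$, that $\phi$ is smooth, and that $u(\cdot,t_0)-\phi$ has a strict maximum over $\overline B_\rho(x_0)\subset B_2$ at $x_0$. If $p<2$, suppose also that $\nabla\phi(x_0)\neq0$. Let $S(t)=\max_{\overline B_\rho(x_0)}(u(\cdot,t)-\phi)$. Then $D^-S(t_0)<\infty$, and

$$D^-S(t_0)\le\beta(Lu(x_0,t_0))\qquad\text{if }t_0\notin\mathcal N .$$

*Proof.* Let $\mathcal N$ be the complement of the set of Lebesgue points of the map $t\mapsto u(\cdot,t)\in X:=L^1(K^1\mathrm dz)$. Fix $\delta<\rho/2$ and put

$$T(x,t)=\int_{|y-x|>\delta}J(u(y,t)-u(x,t))K(y-x)\,\mathrm dy .$$

Let $x_t$ be a maximizer at time $t$, so that $x_t\to x_0$ as $t\to t_0$. If $\chi\in C^1$ touches $S$ from above at a time $t$ near $t_0$, then $\phi+\chi$ touches $u$ from above at $(x_t,t)$. By (2.3) and (2.4),

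$$\chi'(t)\le\beta\big(C_\phi\delta^\mu+T(x_t,t)\big).\tag{2.5}$$

The right side is bounded, so $S(t)-C't$ is nonincreasing near $t_0$ for some $C'$. Thus $D^-S(t_0)<\infty$, the function $S$ is differentiable a.e. near $t_0$, and $S(t_0)-S(t_0-h)\le\int_{t_0-h}^{t_0}S'$. At a point of differentiability, $S$ can be touched from above by a $C^1$ function, so (2.5) holds for $S'$.

Since $J$ is $\nu$-Hölder on $[-1,1]$ and translations are continuous in $L^1$,

$$T(x_t,t)\le T(x_0,t_0)+o(1)+C_\delta\|u(\cdot,t)-u(\cdot,t_0)\|_X^\nu\qquad(t\to t_0).$$

The last term is bounded, and if $t_0\notin\mathcal N$ its mean over $(t_0-h,t_0)$ tends to zero. Hence $D^-S(t_0)\le\beta(C_\phi\delta^\mu+T(x_0,t_0))$. Let $\delta\to0$. ∎

We combine this with a classical fact.

**Lemma 2.2.** Let $S\in C([a,b])$ with $S(a)\le c$. Suppose that on $\{t\in(a,b):S(t)>c\}$ we have $D^-S<\infty$ everywhere and $D^-S\le0$ almost everywhere. Then $S\le c$.

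*Proof.* Choose open sets $O_j$, each containing the exceptional null set, with $|O_j|<\varepsilon2^{-j}$. The function $S(t)-\varepsilon t-\sum_{j\ge1}|O_j\cap[a,t]|$ has $D^-<0$ at every point of $\{S>c\}\cap(a,b)$. It is therefore nonincreasing on each component of that set. Let $\varepsilon\to0$. ∎

## 3. A two-point inequality

We use the following concave moduli.

* **Case I:** $\sigma\le p-2$. Let $\alpha\in\{\alpha_*,1\}$ and $\omega(r)=r^\alpha$.
* **Case II:** $\sigma>p-2$. Let $\alpha=\alpha_*=1$. Put $\omega(r)=r-\frac12r^{1+\kappa}$ for $r\le1$ and $\omega(r)=\frac12$ for $r\ge1$, where $0<\kappa\le\frac12$.

**Proposition 3.1.** There are $\kappa$, $m\ge2$ and $d_0>0$ with the following property. Let $0<d\le d_0$ and $\Lambda=d^{-m}$, and let $\lambda\in C^2(B_d(x))$ satisfy

$$\lambda(x)=\Lambda,\qquad|\nabla\lambda|\le\Lambda/d,\qquad|D^2\lambda|\le\Lambda/d^2.\tag{3.1}$$

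Let $u:\mathbb R^n\to[-\frac12,\frac12]$ be Borel. Suppose that $u(x')-u(y')-\lambda(x')\omega(|x'-y'|)$ attains a positive maximum over $B_d(x)\times\mathbb R^n$ at $(x,y)$. Then $Lu(x)<Lu(y)$. If $\alpha=\alpha_*$, then moreover

$$\beta(Lu(y))-\beta(Lu(x))\ge\Lambda\,\omega(|x-y|)/d.\tag{3.2}$$

*Proof.* We fix $\kappa$ and $m$ during the proof, and choose $d_0$ last.

**Step 1: consequences of maximality.** Put

$$h=x-y,\quad r=|h|,\quad D=u(x)-u(y),\quad E=\Lambda\omega(r),\quad R=E^{p-2}r^{-\sigma}.$$

Then $0<E<D\le1$, so $r\le2d^m$. Let $F(z)=u(x+z)-u(x)$ and $G(z)=u(y+z)-u(y)$. For $|z|<d$, maximality gives

$$\begin{aligned}F(z)&\le\overline F(z):=\lambda(x+z)\,\omega(|h+z|)-E,\\ G(z)&\ge\underline G(z):=E-\Lambda\,\omega(|h-z|),\\ F(z)-G(z)&\le E|z|/d.\end{aligned}$$

By concavity, $\omega$ is subadditive and $\omega(r)|z|/d\le\omega(|z|)$. Hence $\overline F\le3\Lambda|z|^\alpha$ and $\underline G\ge-\Lambda|z|^\alpha$. Wherever $F>G$, both $|F|$ and $|G|$ are therefore at most $3\Lambda|z|^\alpha$. By (2.2),

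$$J(F)-J(G)\le C(\Lambda|z|^\alpha)^{p-1-\nu}(E|z|/d)^\nu\qquad(|z|<d).\tag{3.3}$$

The functions $\overline F$ and $\underline G$ vanish at $0$. Since $r/d$ is small, their gradients at $0$ have length comparable to $E/r$, and their Hessians on $B_{r/2}$ are bounded by $CE/r^2$. By (2.3), for $\varepsilon\le\frac12$ and every even kernel $0\le k\le K$,

$$\Big|\mathrm{P.V.}\int_{B_{\varepsilon r}}J(\overline F)\,k\Big|+\Big|\mathrm{P.V.}\int_{B_{\varepsilon r}}J(\underline G)\,k\Big|\le CER\,\varepsilon^\mu.\tag{3.4}$$

In particular, $Lu(x)<\infty$ and $Lu(y)>-\infty$ exist. If either is infinite there is nothing to prove, so assume that both are finite.

Finally, a change of variables gives, for every $\rho>0$,

$$\begin{aligned}L_{K^\rho}u(y)-L_{K^\rho}u(x)={}&\int\big[J(G)-J(G-D)\big]K^\rho(z-h)\,\mathrm dz\\&+\int J(G)\big[K^\rho(z)-K^\rho(z-h)\big]\,\mathrm dz.\end{aligned}\tag{3.5}$$

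**Step 2: Case I.** For a small constant $\varepsilon_0\in(0,1)$ define

$$\ell=\sup\{|z|:\ |G(z)|\ge\varepsilon_0D|z|/r\}.$$

Since $G(h)=D$ and $|G|\le1$, we have $r\le\ell\le r/(\varepsilon_0E)\le d^m/\varepsilon_0$.

Take $\rho=2\ell$ in (3.5). The first integrand is at least $cD(|G|+D)^{p-2}K^\rho(z-h)$. The second vanishes for $|z|\le\ell$. For $|z|>\ell$ we have

$$|K^\rho(z)-K^\rho(z-h)|\le C\frac r{|z|}K^\rho(z-h),\qquad|G(z)|\le\varepsilon_0D\frac{|z|}r .$$

So the second integrand is at most $C\varepsilon_0D|G|^{p-2}K^\rho(z-h)$ in absolute value. Fixing $\varepsilon_0$ small, we obtain

$$L_{K^\rho}u(y)-L_{K^\rho}u(x)\ge cD\int(|G|+D)^{p-2}K^\rho(z-h)\,\mathrm dz .$$

By the definition of $\ell$, there is $z_0$ with $|z_0|\le\ell$ and

$$|G(z_0)|\ge\frac{\varepsilon_0D\ell}{2r}\ge\frac{\varepsilon_0}2\Lambda\ell^\alpha .$$

For $|z|\le2\ell$, the points $y+z$ and $y+z_0$ lie in $B_d(x)$. Maximality then gives $|G(z)-G(z_0)|\le D+2\Lambda|z-z_0|^\alpha$. Thus $|G|+D\ge\frac{\varepsilon_0}4\Lambda\ell^\alpha$ on a ball of radius $c\ell$ about $z_0$, and

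$$L_{K^\rho}u(y)-L_{K^\rho}u(x)\ge cE\Lambda^{p-2}\ell^{\alpha(p-2)-\sigma}.$$

On the other hand, (3.3) and $\alpha(p-2)\ge\sigma$ give

$$L_{K_\rho}u(x)-L_{K_\rho}u(y)\le CE\Lambda^{p-2}\ell^{\alpha(p-2)-\sigma}\,\frac\ell d .$$

Since $\ell/d\le d/\varepsilon_0$, for small $d_0$ we conclude that

$$Lu(y)-Lu(x)\ge cE\Lambda^{p-2}\ell^{\alpha(p-2)-\sigma}>0.\tag{3.6}$$

If $\alpha=\alpha_*$, then $R=\Lambda^{p-2}$ and this lower bound equals $cER$.

**Step 3: Case II.** Now $\mu<2$, $\mu-1<\nu$ and $ER\simeq\Lambda^{p-1}r^{\mu-1}$. Fix $b$ with $\max\{0,\mu-1\}<b<\nu$, and put

$$\varepsilon=r^{(\nu-b)/4},\qquad\theta=\tfrac14(2^\kappa-1)r^\kappa .$$

Then $2\omega(r)-\omega(2r)=4\theta r$.

Take $\rho=d$. The first integral in (3.5) is nonnegative, so

$$L_{K^d}u(y)-L_{K^d}u(x)\ge-Crd^{-1-\sigma}\ge-CER\,r^{2-\mu}d^{-1-\sigma}.$$

We estimate $\mathrm{P.V.}\int(J(G)-J(F))K_d$ from below on three regions.

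* On $B_{\varepsilon r}$ the integral is at least $-CER\,\varepsilon^\mu$, by (3.4).
* On $B_{\theta r}(h)$ we have $\underline G-\overline F\ge\Lambda(2\theta r-6r^2/d)\ge\Lambda\theta r$, provided $6r/d\le\theta$. Also $|\overline F|,|\underline G|\le C\Lambda r$ there. Hence $J(G)-J(F)\ge J(\underline G)-J(\overline F)\ge c(\Lambda r)^{p-1}\theta^p$, and the integral is at least $cER\,\theta^{n+p}$.
* On the rest of $B_d$, (3.3) bounds the integral from below by
$$-C\Lambda^{p-1}(r/d)^\nu\int_{\varepsilon r}^\infty\varrho^{\mu-2-b}\,\mathrm d\varrho\ \ge\ -CER\,d^{-1}r^{\nu-b}\varepsilon^{-2}.$$

The negative terms total at most $CER\,d^{-1-\sigma}r^{\tau}$, where

$$\tau=\min\{2-\mu,\ \mu(\nu-b)/4,\ (\nu-b)/2\}\in(0,1)$$

does not depend on $\kappa$ or $m$. Recall that $1/d\le(2/r)^{1/m}$ and that $r\to0$ as $d\to0$. Choose $\kappa$ and $1/m$ so small that $\kappa(n+p)+(1+\sigma)/m<\tau$. Then for small $d_0$ we have $6r/d\le\theta$ and

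$$Lu(y)-Lu(x)\ge c\,r^{\kappa(n+p)}ER>0.\tag{3.7}$$

**Step 4: proof of (3.2).** Let $\alpha=\alpha_*$. We have shown that $Lu(y)-Lu(x)\ge c\vartheta ER$, where $\vartheta=1$ in Case I and $\vartheta=r^{\kappa(n+p)}$ in Case II.

If $p<2$, then $\gamma=1/(p-1)>1$, and

$$\beta(Lu(y))-\beta(Lu(x))\ge c(\vartheta ER)^\gamma=cE(\vartheta r^{-\sigma})^\gamma .$$

If $p\ge2$, Step 1 gives

$$\max\{Lu(x),-Lu(y)\}\le CER+C\int_{|z|>r/2}\min\{1,\Lambda|z|^\alpha\}^{p-1}K\le CR .$$

Indeed, in Case I the integral is at most $C\Lambda^{\sigma/\alpha}=CR$. In Case II it is at most $\int_{|z|>r/2}(\Lambda|z|)^{p-2}K\le CR$. So $[Lu(x),Lu(y)]$ contains an interval of length $c\vartheta ER$ lying in some $[-C'R,C'R]$. There $\beta'\ge cR^{\gamma-1}$, and therefore

$$\beta(Lu(y))-\beta(Lu(x))\ge cE\,\vartheta R^\gamma .$$

Here $R=d^{-m(p-2)}$ in Case I, and $R\ge cr^{-(2-\mu)}$ in Case II.

In every case, the factor multiplying $E$ exceeds $1/d$ if $\kappa$ and $1/m$ are small enough and $d_0$ is then chosen small. ∎

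## 4. Regularity in space

**Proposition 4.1.** Every solution of (2.1) satisfies $|u(x,t)-u(y,t)|\le C|x-y|^{\alpha_*}$ for $x,y\in\overline B_{3/2}$ and $-\frac32\le t\le0$.

*Proof.* Take $\omega,m,d_0$ from Proposition 3.1 with $\alpha=\alpha_*$. On $\mathcal O=B_{\sqrt3}\times(-\frac74,0]$ let

$$\eta=\tfrac18(3-|x|^2)(t+\tfrac74),\qquad\lambda=(d_1\eta)^{-m},$$

where $d_1\le\min\{d_0,1/(8m)\}$. The quantities $\eta,|\nabla\eta|,|D^2\eta|,|\eta_t|$ are all at most $1$. For $(x,t)\in\mathcal O$ and $y\in\mathbb R^n$ put

$$\varphi=\lambda(x,t)\,\omega(|x-y|),\qquad\Phi=u(x,t)-u(y,t)-\varphi,\qquad S(t)=\sup_{x,y}\Phi\ge0 .$$

It suffices to show that $S\equiv0$.

Fix $d_1$ so small that $\Phi>0$ forces $|x-y|<1/100$, and hence $y\in B_{7/4}$. Let $\varepsilon>0$. By uniform continuity of $u$, the distance $|x-y|$ is bounded below on $\{\Phi\ge\varepsilon\}$. Hence $\eta$ is bounded below there too, and this set is compact. It follows that $S$ is continuous, tends to $0$ as $t\downarrow-\frac74$, and is attained whenever it is positive.

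Suppose that $S(t_0)>0$ with $t_0<0$, and let $(x,y)$ be a maximizer. Put $d=d_1\eta(x,t_0)$ and $E=\varphi(x,y,t_0)$. On $B_d(x)$ we have $\eta(\cdot,t_0)\ge(1-d_1)\eta(x,t_0)$. Together with $md_1\le\frac18$, this gives (3.1) for $\lambda(\cdot,t_0)$. Also $|\varphi_t(x,y,t_0)|\le E/(8d)$.

By Taylor's formula, there are quadratic polynomials $\phi_1,\phi_2$ such that

$$\varphi(x',y',t_0)\le\phi_1(x')+\phi_2(y')\qquad\text{on }\overline B_\rho(x)\times\overline B_\rho(y)$$

for some small $\rho$, with equality exactly at $(x,y)$. By Step 1 of the previous proof, $\nabla\phi_1(x)$ and $\nabla\phi_2(y)$ are nonzero. Let

$$S_1(t)=\max_{\overline B_\rho(x)}(u(\cdot,t)-\phi_1),\qquad S_2(t)=\max_{\overline B_\rho(y)}(-u(\cdot,t)-\phi_2).$$

At $t=t_0$ these maxima are strict, and are attained at $x$ and $y$. For small $\rho$ and for $t\le t_0$ near $t_0$,

$$S(t)\ge S_1(t)+S_2(t)-(t_0-t)E/d,$$

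with equality at $t_0$. Lemma 2.1, applied to $u$ and $-u$, gives $D^-S(t_0)<\infty$. If $t_0\notin\mathcal N$, it also gives

$$D^-S(t_0)\le\beta(Lu(x,t_0))-\beta(Lu(y,t_0))+E/d\le0,$$

by (3.2). Lemma 2.2 now shows that $S\equiv0$. ∎

**Proof of Theorem 4(b).** Normalize so that $|v|\le\frac12$. Use the same function $\Phi$, with $\alpha=1$ and the weight $\lambda(\cdot,0)$. A positive supremum would be attained at some $(x,y)$. The equation would give $Lv(x)\ge0\ge Lv(y)$, contradicting the first assertion of Proposition 3.1. Hence $\Phi\le0$. ∎

## 5. Regularity in time by barriers

This step is standard; compare [HL2, JSU]. Let $A$ be the constant of Proposition 4.1. Fix $x_0\in B_1$ and $0<\rho\le\frac14$, and put

$$\phi(x)=A\rho^{\alpha_*}\big(|x-x_0|/\rho\big)^{\max\{2,p'\}},\qquad S(t)=\max_{\overline B_{3/2}}(u(\cdot,t)-\phi).$$

By Proposition 4.1, every maximizer $x_t$ lies in $\overline B_\rho(x_0)$, and $0\le S(t)-u(x_0,t)\le A\rho^{\alpha_*}$. Moreover,

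$$\mathrm{P.V.}\int_{B_\rho}J(\phi(x_t+z)-\phi(x_t))K\le C\rho^{\alpha_*(p-1)-\sigma}.$$

For $p\ge2$ this is (2.3). For $p<2$, rescale to $\rho=1$ and let $a=|x_t-x_0|\le1$. The region $|z|<a/2$ contributes at most $Ca^\mu$, by (2.3). On the remaining region the integrand is at most $C|z|^pK$.

It follows that $Lu(x_t,t)\le B(\rho)$, where

$$B(\rho)=C\rho^{\alpha_*(p-1)-\sigma}+C\int_{|z|>\rho}\min\{1,|z|^{\alpha_*}\}^{p-1}K .$$

As in Lemma 2.1, any $C^1$ function touching $S$ from above has derivative at most $\beta(B(\rho))$ at the touching point. So $S(t)-\beta(B(\rho))\,t$ is nonincreasing. The same argument applies to $-u$, and we obtain

$$|u(x_0,t)-u(x_0,\tau)|\le A\rho^{\alpha_*}+\beta(B(\rho))\,|t-\tau|\qquad(-1<t,\tau\le0).$$

* If $\sigma<p-1$, then $\alpha_*(p-1)>\sigma$ and $B(\rho)\le C$. Let $\rho\to0$.
* If $p<2$ and $\sigma=p-1$, then $B(\rho)\le C\log(1/\rho)$. Take $\rho=|t-\tau|/4$.
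* If $p<2$ and $\sigma>p-1$, then $B(\rho)\le C\rho^{p-1-\sigma}$. Take $\rho=\frac14|t-\tau|^{(p-1)/\sigma}$.

Together with Proposition 4.1, this proves **Theorem 3**. It also proves the estimates of Theorems 1 and 4(a) when $\sigma<p-1$.

## 6. Lipschitz continuity in time for $p\ge2$ and $sp\ge p-1$

In this section $0<\mu\le1$ and $\alpha_*=1$. For $0<\varepsilon<1$, let $\beta_\varepsilon$ be linear on $[-\varepsilon,\varepsilon]$ and equal to $\beta$ outside $(-\varepsilon,\varepsilon)$. It is odd, increasing and Lipschitz, and $\beta(a)\le\beta_\varepsilon(a+2\varepsilon)$ for all $a$.

### 6.1. An a priori estimate

**Proposition 6.1.** Let $k$ be a bounded even kernel with $0\le k\le K$, and let $U$ be Lipschitz on $\mathbb R^n\times[-\frac54,0]$. Suppose that, for a.e. $t$,

$$U_t=\beta_\varepsilon(L_kU+f)\qquad\text{at every }x\in B_{5/4}.$$

Suppose also that $U$ and $f$ are bounded by $A$ and are $A$-Lipschitz in $x$. Then $|L_kU|\le C$ in $Q_1$. The constant depends on $A$, but not on $k$, $\varepsilon$ or the Lipschitz constant of $U$ in time.

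*Proof.* Let $w=L_kU$. It is bounded and continuous, because $k$ is integrable. Constants in this proof may depend on $A$.

**Claim.** *Let $d$ be small and $M=d^{-1-\sigma}$. If $|w|\le M$ on a cylinder $B_{2d}(x_0)\times[t_0-d,t_0]\subset Q_{5/4}$, then $|w(x_0,t_0)|\le\frac78M$.*

The claim implies the proposition. Suppose that $|w(x_0,t_0)|=M_0$ is large at a point of $Q_1$, and put $M_i=(9/8)^iM_0$. If $|w(x_i,t_i)|\ge M_i$, then $|w(x_i,t_i)|>\frac78M_{i+1}$. The claim therefore yields a point $(x_{i+1},t_{i+1})$, within distance $3M_{i+1}^{-1/(1+\sigma)}$, at which $|w|\ge M_{i+1}$. If $M_0$ exceeds a suitable constant, these distances sum to less than $\frac14$. The process then never stops, which contradicts the boundedness of $w$.

To prove the claim, translate $(x_0,t_0)$ to the origin. By symmetry it suffices to bound $w(0,0)$ from above.

**Step 1: localization.** Let $k^\flat=k\mathbf 1_{B_d}$ and $w^\flat=L_{k^\flat}U$. The functions $w-w^\flat$ and $f$, and their spatial Lipschitz constants, are bounded by $Cd^{-\sigma}=CdM$. On $B_{2d}\times[-d,0]$ set

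$$\psi=\frac{2(|x|-t)}d,\qquad Z=\frac{w^\flat}M-\psi,\qquad b=\psi+\frac{f+w-w^\flat}M .$$

For small $d$ the following hold:

* $-8\le Z\le2$, and $Z\le0$ if $|x|\ge d$ or $t=-d$;
* $-\frac18\le b\le7$, and $b$ is $(3/d)$-Lipschitz in $x$;
* $U_t=\beta_\varepsilon(M(Z+b))$.

We suppress the time variable. If $Z(x)>\max\{\frac14,Z(y)\}$, then

$$U_t(x)-U_t(y)\ge M^\gamma\Big[c\,(Z(x)-Z(y))-C\frac{|x-y|}d\Big].\tag{6.1}$$

To see this, add and subtract $\beta_\varepsilon(M(Z(x)+b(y)))$. Both $Z(x)+b(x)$ and $Z(x)+b(y)$ lie in $[\frac18,9]$, and $Z(x)-Z(y)\le10$. The function $\xi\mapsto\beta_\varepsilon(M\xi)$ is increasing and equals $M^\gamma \xi^\gamma$ for $\xi\ge\frac1{16}$. These facts give (6.1).

**Step 2: an energy inequality.** Consider the symmetric kernel

$$a(x,y)=(p-1)|U(x)-U(y)|^{p-2}k^\flat(x-y)\le C|x-y|^{\mu-2-n}.$$

For a.e. $t$ and all $x\in B_d$,

$$w^\flat_t(x)=\int a(x,y)\,(U_t(y)-U_t(x))\,\mathrm dy .$$

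Fix a level $l\in[\frac14,\frac34]$. Let $g=(Z-l)_+$ and $\Gamma(x,y)=(g(x)-g(y))_+$. All integrals below are over $B_{2d}$. Symmetrizing gives

$$\frac12\,\partial_t\!\int g^2=-\frac1M\iint a\,\Gamma\,(U_t(x)-U_t(y))+\frac2d\int g .$$

Inequality (6.1) applies wherever $\Gamma>0$. Since $M^{1-\gamma}\le M$, we get

$$\frac{M^{1-\gamma}}2\,\partial_t\!\int g^2\le\iint a\,\Gamma\Big[C\frac{|x-y|}d-c\,(Z(x)-Z(y))\Big]+\frac{2M}d\int g.\tag{6.2}$$

Next we use that $w^\flat$ and $a$ are built from the same function $U$. On $\{g>0\}$ we have $w^\flat\ge M/4$, so

$$\frac M4\int g\le\int g\,w^\flat=\iint\Gamma\,J(U(y)-U(x))\,k^\flat(x-y)\le A\iint a\,\Gamma\,|x-y|.\tag{6.3}$$

This takes the place of coercivity. It is similar in spirit to the weighted Poincaré inequalities of [DS].

Add $12/d$ times (6.3) to (6.2). This gives, for some $C_1\ge1$,

$$\frac{M^{1-\gamma}}2\,\partial_t\!\int g^2+\frac Md\int g\le c\iint a\,\Gamma\Big[C_1\frac{|x-y|}d-(Z(x)-Z(y))\Big].$$

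Discard the pairs for which the bracket is not positive. For the remaining pairs with $\Gamma>0$, the bracket is at most $C_1|x-y|/d$.

Now rescale space and time by the factor $d$, keeping the names of the functions. The cylinder becomes $B_2\times[-1,0]$. Since $d^{\mu-1}/M=d^p$, we obtain

$$\frac1{2M^\gamma}\,\partial_t\!\int g^2+\int g\le Cd^p\iint_{\mathcal P}\Gamma(x,y)\,|x-y|^{\mu-1-n},\tag{6.4}$$

where

$$\mathcal P=\{(x,y)\in B_2\times B_2:\ |x-y|<1,\ Z(x)-Z(y)<C_1|x-y|\}.$$

**Step 3: iteration.** For $j\ge0$ put

$$l_j=\tfrac34-2^{-j-1},\qquad\rho_j=2^{-j-2}/C_1,\qquad Y_j=\sup_{-1\le t\le0}|\{Z(\cdot,t)>l_j\}| .$$

Let $N=\max\{n+2,\,2n/\mu\}$. We prove by induction that, for small $d$,

$$Y_j\le|B_1|\,2^{-N(j-1)}.\tag{6.5}$$

This is clear for $j=0,1$. Assume it for all indices up to some $j\ge1$, and take $g=(Z-l_j)_+$.

Suppose that $(x,y)\in\mathcal P$, that $g(x)>0$, and that $|x-y|\le\rho_i$ for some $i\le j-1$. Then $Z(y)>l_j-2^{-i-2}\ge l_i$. We split the double integral in (6.4) accordingly.

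* Pairs with $|x-y|>\rho_0$ contribute at most $C\int g$, since $\Gamma\le g(x)$.
* For $0\le i\le j-2$, pairs with $\rho_{i+1}<|x-y|\le\rho_i$ contribute at most $\rho_{i+1}^{-n-1}Y_i\int g$. By (6.5) and $N\ge n+2$, the sum over $i$ is at most $C\int g$.
* For pairs with $|x-y|\le\rho_{j-1}$ and $\Gamma>0$, both points lie in $\{Z>l_{j-1}\}$, and $\Gamma\le C_1|x-y|$. Every measurable set $\Sigma$ satisfies $\int_\Sigma|x-y|^{\mu-n}\mathrm dy\le C|\Sigma|^{\mu/n}$. So these pairs contribute at most $CY_{j-1}^{1+\mu/n}$.

The constants do not depend on $j$. For small $d$, the terms $Cd^p\int g$ are absorbed by half of $\int g$. Using $g^2\le2g$, we find

$$\frac1{2M^\gamma}\,\partial_t\!\int g^2+\frac14\int g^2\le Cd^p\,Y_{j-1}^{1+\mu/n}.$$

Since $g=0$ at $t=-1$, it follows that $\int g^2\le Cd^pY_{j-1}^{1+\mu/n}$ at all times. By Chebyshev's inequality and $N\mu/n\ge2$,

$$Y_{j+1}\le Cd^p\,4^j\,Y_{j-1}^{1+\mu/n}\le Cd^p\,2^{-Nj}.$$

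This closes the induction once $Cd^p\le|B_1|$.

By (6.5) and continuity, $Z\le\frac34$ everywhere. Hence $w(0,0)\le\frac34M+CdM\le\frac78M$, which proves the claim. ∎

### 6.2. Approximation

Let $u$ solve (2.1). We approximate it by functions to which Proposition 6.1 applies.

By Proposition 4.1, $u$ is Lipschitz in $x$ on $\overline B_{3/2}\times[-\frac32,0]$. Since $J$ is locally Lipschitz and $\nabla K^{1/8}\in L^1$, so is the bounded function

$$f(x,t)=L_{K^{1/8}}u(x,t)=\int J(u(y,t)-u(x,t))\,K^{1/8}(y-x)\,\mathrm dy .$$

Extend both functions from $\overline B_{3/2}$ to $\mathbb R^n$ by composing with the nearest-point projection, and call the extensions $\tilde u$ and $f$. Then $Lu=L_{K_{1/8}}\tilde u+f$ in $B_{11/8}$, wherever either side is defined. Fix a constant $A\ge2$ such that $A/2$ bounds $\tilde u$, $f$ and their spatial Lipschitz constants.

Let $k=K_{1/8}\mathbf 1_{\{|z|>\varepsilon\}}$ and $\zeta(x)=(\frac{11}8-|x|)_+$. For a large parameter $P$ put

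$$H(x,a)=a+P\big[(a-\zeta(x))_+-(-a-\zeta(x))_+\big].$$

Consider the ordinary differential equation in $C_b(\mathbb R^n)$

$$U_t=\beta_\varepsilon\big(L_kU+f+H(x,\tilde u-U)\big),\qquad U(\cdot,-\tfrac32)=\tilde u(\cdot,-\tfrac32).\tag{6.6}$$

Its right side is locally Lipschitz in $U$ and strongly measurable in $t$. Picard iteration gives a local solution, which is Lipschitz in $t$ and differentiable in $C_b$ for a.e. $t$.

Equation (6.6) has a comparison principle. Indeed, let $U_1$ be a bounded subsolution and $U_2$ a bounded supersolution. Monotonicity of $J$, $H$ and $\beta_\varepsilon$ gives $\partial_t(U_1-U_2)\le C_\varepsilon\|(U_1-U_2)_+\|_\infty$ wherever $U_1>U_2$, and Gronwall's lemma applies.

**(i) $|U|\le A$.** The constants $A$ and $-A$ are a supersolution and a subsolution, respectively. In particular, $U$ exists up to $t=0$.

**(ii) $U$ is $A$-Lipschitz in $x$.** Since $\zeta$ is $1$-Lipschitz,

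$$H(x,a-\tfrac A2|h|)\le H(x+h,a)-\tfrac A2|h| .$$

Hence $U(x+h,t)+A|h|$ is a supersolution, and it lies above $U$ initially.

**(iii) $|U-\tilde u|\le\zeta+\varepsilon$ if $P$ is large.** By uniform continuity, there is $\hat u$, uniformly Lipschitz in $t$, with $|\hat u-\tilde u|\le\varepsilon/3$. Wherever $U>\hat u+\zeta+2\varepsilon/3$, we have $U_t\le\beta_\varepsilon(C_\varepsilon-P\varepsilon/3)$, with $C_\varepsilon$ independent of $P$. For large $P$ this is at most $-\|\hat u_t\|_\infty$. Therefore $U\le\hat u+\zeta+2\varepsilon/3$. The lower bound is symmetric. We fix such a $P$; no constant below depends on it.

**(iv) $|U-\tilde u|\le C\delta$, where $\delta=\varepsilon^{\mu/2}\ge\varepsilon$.** Consider the continuous function

$$S(t)=\sup_{x,y\in\mathbb R^n}\Big[\tilde u(x,t)-U(y,t)-\frac{|x-y|^2}\delta\Big].$$

By (ii), $S(-\frac32)\le A^2\delta$. Suppose that $S(t)>C_2\delta$ at some $t<0$, where $C_2\ge1+A^2$ is chosen below. By (ii) and (iii), the supremum is attained at a point $(x,y)$ with $|x|<\frac{11}8$ and $|x-y|\le A\delta$.

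Suppressing $t$, maximality gives

$$\tilde u(x+z)-\tilde u(x)\le\min\Big\{U(y+z)-U(y),\ \frac{2(x-y)\cdot z+|z|^2}\delta\Big\}.$$

Use the first bound for $|z|>\varepsilon$. For $|z|\le\varepsilon$ use the second; by (2.3) it contributes at most $C\varepsilon^\mu/\delta=C\delta$. Thus

$$Lu(x)\le L_kU(y)+f(y)+C\delta .$$

Also $\tilde u(y)-U(y)\ge(C_2-A^2)\delta>0$, and so $H(y,\tilde u(y)-U(y))\ge(C_2-A^2)\delta$. For a large enough constant $C_2$, and at every such $t$ where (6.6) holds, we obtain

$$\beta(Lu(x,t))\le\beta_\varepsilon(Lu(x,t)+2\varepsilon)\le U_t(y,t).$$

Apply Lemma 2.1 on a small ball about $x$ with $\phi(x')=|x'-y|^2/\delta+|x'-x|^2$, and call the resulting maximum function $S_1$. Then $S\ge S_1-U(y,\cdot)$, with equality at $t$. Hence on $\{S>C_2\delta\}$ we have $D^-S<\infty$ everywhere and $D^-S\le0$ almost everywhere. By Lemma 2.2, $\tilde u-U\le C_2\delta$. The opposite bound follows by changing signs.

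**Conclusion.** On $B_{5/4}$ we have $\zeta\ge\frac18$. For small $\varepsilon$, (iv) therefore gives $H(x,\tilde u-U)=\tilde u-U$ there. By (i) and (ii), Proposition 6.1 applies with $f+\tilde u-U$ in place of $f$ and $2A$ in place of $A$. So $|U_t|\le C$ in $Q_1$, uniformly in $\varepsilon$. Letting $\varepsilon\to0$ and using (iv),

$$|u(x,t)-u(x,\tau)|\le C|t-\tau|\qquad\text{in }Q_1 .$$

With Proposition 4.1 and Section 5, this proves **Theorem 1** and the estimate in **Theorem 4(a)**. ∎

## 7. Persistent cusps

We prove Theorem 2 and its counterpart in Theorem 4(a). Let $\sigma<p-2$ and $\alpha_*<\alpha<1$, and take $c_0=2$. Write $\|\cdot\|_\alpha$ for the norm of $C^\alpha(\mathbb R^n)$.

Since $\alpha(p-2)>\sigma$, we have $\int\min\{1,|z|^\alpha\}^{p-2}K<\infty$. So for $u_1,u_2$ in a bounded subset of $C^\alpha(\mathbb R^n)$, the integrals $Lu_i$ converge absolutely, and (2.2) gives

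$$\|Lu_1-Lu_2\|_\infty\le C\|u_1-u_2\|_\infty .$$

Taking $u_2=0$ and $u_2=u_1(\cdot+h)$ shows also that $\|Lu_1\|_\alpha\le C$.

Let $u_0(x)=\min\{|x|^\alpha,1\}$. Then $Lu_0(0)>0$. Hence there are $\rho,\delta\in(0,\frac12)$ and $c>0$ such that $Lu\ge c$ in $B_{2\rho}$ for every $u$ in

$$\mathcal B=\{u:\ \|u-u_0\|_\alpha\le\delta\}.$$

Choose $\chi\in C_c^\infty(B_{2\rho})$ with $\chi=1$ on $B_\rho$, and set $\mathcal F(u)=\chi\,\beta(Lu)$. Because $\beta$ is smooth on $[c,\infty)$, the map $\mathcal F$ is bounded from $\mathcal B$ to $C^\alpha$, and it is Lipschitz for the supremum norm.

Equip $\mathcal B$ with the supremum norm, for which it is complete. For small $T$, the map

$$u\longmapsto u_0+\int_0^t\mathcal F(u(\tau))\,\mathrm d\tau$$

is a contraction of $C([-T,0];\mathcal B)$. Its fixed point is $C^1$ in time and satisfies $u_t=\beta(Lu)$ pointwise in $B_\rho\times[-T,0]$. It is a viscosity solution there: if $\phi$ touches $u$ from above, then $\phi_t=u_t$ and $L\phi^{(r)}\ge Lu$ at that point, and likewise from below.

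Since $u(\cdot,t)\in\mathcal B$,

$$u(x,t)-u(0,t)\ge(1-\delta)|x|^\alpha\qquad(|x|\le1,\ -T\le t\le0).$$

For small $\lambda>0$, the function $v(x,t)=u(\lambda x,\lambda^{\sigma\gamma}t)$ is the required solution in $Q_2$. ∎
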